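\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\title[Conserved moments for the Muskat problem]
{Conserved moments for the two-phase Muskat problem and absence of singularities at small slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
Richardson's moments reduce one-phase Hele-Shaw flow to a linear evolution. We prove that such moments also exist for the Muskat problem with two viscous fluids, for every viscosity ratio and in every dimension, when the slope of the interface is small in the Wiener algebra. The moments determine the interface, and they conjugate the flow holomorphically to its linearization. The underlying estimate loses only a bounded amount of analyticity, over any length of time, relative to the linear flow. For periodic planar flows we also prove that an unstable interface with entire initial data cannot become singular while its slope is small in the Wiener algebra. The small-amplitude singularity predicted by Moore for vortex sheets therefore does not occur in the Muskat problem.
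\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem without surface tension, for an interface $y=f(x,t)$, is
\begin{equation}\label{muskat}
\begin{aligned}
\Delta\Phi_{\pm}&=0 &&\text{in }\{\pm(y-f)>0\},\\
f_{t}&=\partial_{y}\Phi_{\pm}-\nabla f\cdot\nabla_{x}\Phi_{\pm} &&\text{on }\{y=f\},\\
\mu_{-}\Phi_{-}-\mu_{+}\Phi_{+}&=-\kappa f &&\text{on }\{y=f\},
\end{aligned}
\end{equation}
with $\nabla\Phi_{\pm}\to0$ as $y\to\pm\infty$ and with $f(\cdot,0)=f_{0}$. The variable $x$ ranges over $\R^{d}$ or over a flat torus of dimension $d\geq1$; the physical cases are $d=1$ and $d=2$. The functions $\Phi_{\pm}$ are the velocity potentials of two fluids obeying Darcy's law, and the viscosities $\mu_{\pm}\geq0$ are normalized by $\mu_{+}+\mu_{-}=1$. Time has been scaled so that $\kappa=1$ in the stable regime and $\kappa=-1$ in the unstable regime, and each regime is the time reversal of the other. Muskat introduced the model for oil and water in a porous medium \cite{muskat}. In a moving frame it also describes the displacement of one fluid by another in a Hele-Shaw cell, as studied by Saffman and Taylor \cite{ST}. Its linearization about the flat interface is $f_{t}=-\kappa\Lambda f$, where $\Lambda=\sqrt{-\Delta}$.

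When one viscosity vanishes, the problem is integrable. Richardson found that the integrals of harmonic functions over the fluid domain evolve linearly \cite{richardson}. These moments lie behind the many exact solutions of the one-phase problem and its connection with integrable hierarchies \cite{GTV,MWZ}. Richardson's argument needs the pressure to be known on the interface, so it fails when both fluids are viscous. Exact two-phase solutions are scarce, as is emphasized in \cite{crowdy,SCH}. Examples are those of Jacquard and S\'eguier \cite{JS}, Howison \cite{howison}, Crowdy \cite{crowdy}, and Akinyemi, Savina, and Nepomnyashchy \cite{ASN}. To our knowledge it has remained open whether the two-phase problem has any counterpart of Richardson's moments.

The stable initial value problem is much better understood. It is locally well-posed \cite{ambrose,CG,MP}. Global solutions with small data were constructed by Siegel, Caflisch, and Howison \cite{SCH} and, in the critical Wiener norm, by Constantin, C\'ordoba, Gancedo, and Strain \cite{CCGS}. The closest result to ours is that of Gancedo, Garc\'ia-Ju\'arez, Patel, and Strain \cite{GGPS}. They allow any viscosity ratio, for $d=1,2$, and show that the radius of analyticity is at least $\nu t$, with $\nu$ smaller than the linear rate.

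The unstable problem is ill-posed in Sobolev spaces \cite{CG,GGPS,SCH}, and one works with analytic data. Solutions which lose regularity have been constructed by solving backward from the singular state \cite{CCFG,SCH}. Such constructions do not tell us what happens to given data, such as $\varepsilon\cos x$. Vortex sheets have the same linear instability, and for them Moore predicted that a sinusoid of size $\varepsilon$ develops infinite curvature while its slope is still $O(1/|\log\varepsilon|)$ \cite{moore}; see also \cite{CO}. It is natural to ask whether the Muskat interface does the same.

We answer both questions, for all $\mu_{\pm}$, for interfaces whose slope is below an absolute constant in the Wiener norm. In every dimension we construct a one-to-one holomorphic map $\cM$, tangent to the identity, such that
\[
\cM(f(t))=e^{-\kappa t\Lambda}\cM(f_{0}),
\]
and we solve the corresponding inverse moment problem. Along the way we show that stable solutions have radius of analyticity at least $t-O(1)$. We also show that the unstable solution with data $\varepsilon\cos x$ stays analytic until time $\log(1/\varepsilon)-O(1)$, when its amplitude has a size independent of $\varepsilon$. For periodic flows with $d=1$ we prove more: no solution with entire data becomes singular before its slope leaves the small regime.

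The obstacle to linearization is that the problem is highly resonant, since $|k_{1}+\cdots+k_{n}|=|k_{1}|+\cdots+|k_{n}|$ whenever the frequencies point in one direction. We show that the nonlinearity vanishes quadratically in the angle at all of these resonances. We then estimate in exponentially weighted Wiener norms, pairing a bound uniform in time with a bound integrated in time. For this technique see Duchon and Robert \cite{DR}, Bae \cite{bae}, and Ambrose, Lopes Filho, and Nussenzveig Lopes \cite{ALN}. As in the work of Chemin \cite{chemin}, our weight is determined by the solution. It also depends on the direction of the frequency, which lets it exploit the null structure in the manner of Alinhac's ghost weight \cite{alinhac}.

Section \ref{prelim} sets up the function spaces and recalls a convergence lemma for holomorphic maps. The null structure is established in Section \ref{null}. The basic estimate is Theorem \ref{existence}, which opens Section \ref{existenceSection}. Our main result on moments is Theorem \ref{moments}, which opens Section \ref{momentSection}. The results on singularities are Theorems \ref{radius} and \ref{noMoore}, at the end of Section \ref{analyticitySection}. Section \ref{conclusion} discusses the scope of the results.

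\section{Preliminaries}\label{prelim}

We write $f(x)=\int\hat f(k)e^{ik\cdot x}\,dk$, where $dk$ is Lebesgue measure in the case of $\R^{d}$ and counting measure on the dual lattice in the case of a torus. The spectrum of $f$ is the support of $\hat f$, and $f$ is band-limited if its spectrum is bounded. Functions may be complex-valued until Section \ref{analyticitySection}; all of our constructions take real data to real solutions.

For $r\in\R$ and a length $\sigma>0$ we set
\[
|f|_{r}=\int e^{r|k|}|\hat f(k)|\,dk,\qquad
\|f\|_{r}=\sigma^{-1}|f|_{r}+|\Lambda f|_{r}.
\]
Thus $|\cdot|_{0}$ is the norm of the Wiener algebra $W$, and $|\Lambda f|_{0}$ bounds the slope of $f$. We abbreviate $\langle k\rangle=\sigma^{-1}+|k|$, and we let $Y_{r}$ be the Banach space with norm $\|\cdot\|_{r}$. For $r>0$ its elements are holomorphic for $|\im x|<r$. For $r<0$ they are understood simply as functions of $k$. Band-limited functions are dense in every $Y_{r}$.

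All constants below are absolute. They do not depend on $\sigma$, $\mu_{\pm}$, $d$, or the torus. We put $\theta_{k}=k/|k|$ and $\theta_{0}=0$, we let $\cR$ be the multiplier $i\theta_{k}$, so that $\nabla=\cR\Lambda$, and we define
\[
\omega(k,l)=|l|-\theta_{k}\cdot l\in[0,2|l|].
\]

Limits will be taken by means of the following form of Vitali's theorem.

\begin{lemma}\label{vitali}
Let $G_{j}$ be uniformly bounded holomorphic maps from an open ball about the origin of one complex Banach space into another. Let $G_{j,n}$ be the term of degree $n$ in the Taylor series of $G_{j}$ at the origin.
\begin{enumerate}
\item On each smaller concentric ball, the $G_{j}$ are Lipschitz uniformly in $j$.
\item If $G_{j,n}(f)$ converges for each $n$ and each $f$ in a dense subspace, then $G_{j}$ converges pointwise.
\item If $G_{j}$ converges pointwise, then the limit is holomorphic. For each $n$, the symmetric $n$-linear maps associated with $G_{j,n}$ are uniformly bounded and converge pointwise.
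\end{enumerate}
\end{lemma}

These facts follow from the Cauchy integral formula and polarization; see \cite{mujica} for background. In (2), the Cauchy estimates dominate the Taylor series by a geometric series, which gives convergence on a dense set, and (1) extends it to the whole ball.

\section{The null structure of the nonlinearity}\label{null}

We first reduce \eqref{muskat} to a single equation,
\begin{equation}\label{equation}
f_{t}=\kappa\big(-\Lambda f+N(f)\big).
\end{equation}

\begin{lemma}\label{symbol}
If $|\Lambda f|_{0}$ is sufficiently small, then \eqref{muskat} takes the form \eqref{equation}, with
\begin{equation}\label{series}
\widehat{N(f)}(k)=\sum_{n\geq2}\int_{k_{1}+\cdots+k_{n}=k}\nu_{n}(k_{1},\dots,k_{n})\prod_{i=1}^{n}|k_{i}|\hat f(k_{i}).
\end{equation}
The symbols $\nu_{n}$ are symmetric, and for nonzero $k_{1},\dots,k_{n}$ they satisfy
\begin{equation}\label{nullBound}
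|\nu_{n}(k_{1},\dots,k_{n})|\leq C_{0}^{n}\max_{2\leq i\leq n}\,(1-\theta_{k_{1}}\cdot\theta_{k_{i}}).
\end{equation}
\end{lemma}

The cancellation at exactly parallel frequencies can be seen in the Craig--Sulem expansion of the Dirichlet--Neumann operator \cite{CS}; what we need is the quantitative bound at all orders. We split Laplace's equation into a forward and a backward equation in the vertical variable, as in \cite{nguyen}.

\begin{proof}
We begin with the lower fluid. Let $v(x,z)=\Phi_{-}(x,z+f(x))$ for $z\leq0$, and put
\[
b=\Lambda f,\qquad a=\cR b=\nabla f,\qquad P=\Lambda v,\qquad B=v_{z}.
\]
The velocity is $(\cR P-aB,B)$. We write the flux through the level sets of $z$ as $P+w$, so that
\begin{equation}\label{flux}
P+w=(1+a\cdot a)B-a\cdot\cR P.
\end{equation}
We regard \eqref{flux} as the definition of $B$ in terms of $P$ and $w$. Laplace's equation becomes
\begin{equation}\label{firstOrder}
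P_{z}=\Lambda B,\qquad w_{z}=\Lambda\big(P-B+\cR\cdot(aB)\big).
\end{equation}

Introduce the bilinear forms
\[
Q_{1}(b,F)=\cR b\cdot\cR F+bF,\qquad Q_{2}(b,F)=\cR\cdot(F\,\cR b)+bF.
\]
If $b$ has frequency $j$ and $F$ has frequency $l$, their symbols are $1-\theta_{j}\cdot\theta_{l}$ and $1-\theta_{j}\cdot\theta_{j+l}$. Set
\[
A_{1}=Q_{1}(b,b)B-Q_{1}(b,P),\qquad A_{2}=Q_{2}(b,B).
\]
Then \eqref{flux} reads $w-A_{1}=(1-b)\big((1+b)B-P\big)$. The second equation of \eqref{firstOrder} is therefore
\[
w_{z}=\Lambda\big(P-(1+b)B+A_{2}\big)=-\Lambda w+\Lambda\Big(\frac{A_{1}-bw}{1-b}+A_{2}\Big).
\]

Let $\cZ$ be the space of functions $F(x,z)$ such that $\hat F(k,\cdot)$ is continuous on $(-\infty,0]$ and vanishes at $-\infty$, with norm $\int\sup_{z}|\hat F(k,z)|\,dk$. Multiplication by elements of $W$ is bounded on $\cZ$, and we look for velocities in this space. The operators
\[
J_{1}F=\int_{z}^{0}\Lambda e^{(z-s)\Lambda}F(s)\,ds,\qquad
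J_{2}F=\int_{-\infty}^{z}\Lambda e^{(s-z)\Lambda}F(s)\,ds
\]
have norm at most one on $\cZ$. Let $p=P|_{z=0}\in W$ be given, with mean zero in the periodic case. Then \eqref{firstOrder} is equivalent to
\begin{equation}\label{fixedPoint}
P=e^{z\Lambda}p-J_{1}(B-P),\qquad w=J_{2}\Big(\frac{A_{1}-bw}{1-b}+A_{2}\Big).
\end{equation}
For small $|b|_{0}$, both $B-P-w$ and the argument of $J_{2}$ have norm at most $C|b|_{0}(\|P\|_{\cZ}+\|w\|_{\cZ})$. Hence \eqref{fixedPoint} is a contraction for the norm $\|P\|_{\cZ}+2\|w\|_{\cZ}$. Its solution is linear in $p$, holomorphic in $b$, and bounded by $C|p|_{0}$. We write $w|_{z=0}=\cK(b)p$.

Suppose now that the spectra of $b$ and $p$ lie in a set $\Gamma$ such that
\begin{equation}\label{cone}
\Gamma+\Gamma\subset\Gamma,\qquad 1-\theta_{j}\cdot\theta_{l}\leq\eta\quad\text{for all }j,l\in\Gamma.
\end{equation}
The set of all frequencies is allowed, with $\eta=2$. The spectra of $P$, $w$, and $B$ then lie in $\Gamma$, so $\|A_{1}\|_{\cZ}+\|A_{2}\|_{\cZ}\leq C\eta|b|_{0}|p|_{0}$. Absorbing the term $bw$ in the second equation of \eqref{fixedPoint}, we find
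\begin{equation}\label{Kbound}
|\cK(b)p|_{0}\leq C\eta|b|_{0}|p|_{0}.
\end{equation}

The upper fluid is treated by the reflection $y\mapsto-y$, which replaces $b$ by $-b$. With $p_{\pm}=\Lambda(\Phi_{\pm}|_{y=f})$, the interface conditions become
\[
f_{t}=(1+\cK(b))p_{-}=-(1+\cK(-b))p_{+},\qquad \mu_{-}p_{-}-\mu_{+}p_{+}=-\kappa b.
\]
This gives \eqref{equation} with
\[
N=b-\Big[\mu_{-}(1+\cK(b))^{-1}+\mu_{+}(1+\cK(-b))^{-1}\Big]^{-1}b.
\]
By \eqref{Kbound} and $\mu_{+}+\mu_{-}=1$, there is $c_{0}>0$ such that $N$ is holomorphic in $b$ for $|b|_{0}<2c_{0}$, and
\begin{equation}\label{Ncone}
|N|_{0}\leq C\eta|b|_{0}^{2}\quad\text{if the spectrum of $b$ lies in }\Gamma.
\end{equation}
Each Taylor coefficient of $N$ is a finite combination of products and of operators which act on each frequency separately. So $N$ has the form \eqref{series}, with symbols that do not depend on the spatial domain.

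It remains to extract \eqref{nullBound}. The construction above applies without change to absolutely convergent sums of exponentials with arbitrary real frequencies. Fix $k_{1},\dots,k_{n}$, and let $\beta$ be the maximum in \eqref{nullBound}. If $\beta<1$, the set $\Gamma=\{l\neq0:1-\theta_{k_{1}}\cdot\theta_{l}\leq\beta\}$ contains every $k_{i}$ and satisfies \eqref{cone} with $\eta=4\beta$. If $\beta\geq1$, the set of all frequencies does so. Take $b=\sum_{i}\tau_{i}e^{ik_{i}\cdot x}$ with $|\tau_{i}|=c_{0}/n$. The coefficient of $\tau_{1}\cdots\tau_{n}$ in $N$ is $n!\,\nu_{n}e^{i(k_{1}+\cdots+k_{n})\cdot x}$. The Cauchy estimate and \eqref{Ncone} give $n!\,|\nu_{n}|\leq C\beta(n/c_{0})^{n}$, and \eqref{nullBound} follows because $n^{n}\leq e^{n}n!$.
\end{proof}

In particular $|\nu_{n}|\leq2C_{0}^{n}$. We may therefore fix $c_{1}<\min\{c_{0},1/(2C_{0})\}$ so small that, for every $r\geq0$,
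\begin{equation}\label{tame}
|N(f)-N(g)|_{r}\leq\tfrac12|\Lambda(f-g)|_{r}\quad\text{if }|\Lambda f|_{r},|\Lambda g|_{r}\leq c_{1}.
\end{equation}
By a solution on an interval $I$ we mean a function $f\in C(I;Y_{0})\cap C^{1}(I;W)$ which satisfies $|\Lambda f|_{0}\leq c_{1}$ and \eqref{equation}.

\begin{lemma}\label{unique}
Let $f$ and $g$ be solutions on $[0,T]$.
\begin{enumerate}
\item If $\kappa=1$, then $|f(t)-g(t)|_{0}$ is nonincreasing.
\item If $\kappa=-1$, if $f(0)=g(0)$, and if $|\Lambda f|_{r},|\Lambda g|_{r}\leq c_{1}$ on $[0,T]$ for some $r>0$, then $f=g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $u=f-g$ satisfies $\partial_{t}|\hat u|\leq-\kappa|k||\hat u|+|\widehat{N(f)}-\widehat{N(g)}|$. For (1), we integrate in $k$ and use \eqref{tame}. For (2), we first multiply by $e^{(r-2t)|k|}$. This shows that $|u(t)|_{r-2t}$ is nonincreasing for $t\leq r/2$, and we repeat the argument on successive intervals.
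\end{proof}

\section{Existence of solutions with a bounded loss of analyticity}\label{existenceSection}

Given $\delta>0$, we call a solution \emph{small} if $|\Lambda f(t)|_{0}<\delta$ for all $t$, and we write $\cB_{r}=\{f\in Y_{r}:\|f\|_{r}<\delta\}$. The linear flow maps $Y_{r}$ to $Y_{r+\kappa t}$. The next theorem says that the nonlinear flow falls short of this by at most $\sigma$, however long the time interval is.

\begin{theorem}\label{existence}
The following holds for every $\delta$ below an absolute constant. Let $\sigma>0$, $r\geq0$, and $f_{0}\in\cB_{r}$. If $\kappa=1$, let $I=[0,\infty)$. If $\kappa=-1$, assume $r\geq\sigma$ and let $I=[0,r-\sigma]$. Then \eqref{equation} has a small solution on $I$ with data $f_{0}$, depending holomorphically on $f_{0}$, and
\begin{gather}
\|f(t)\|_{r+\kappa t-\sigma}\leq\|f_{0}\|_{r}\quad\text{for }t\in I,\label{supBound}\\
\int_{I}\|N(f(t))\|_{r+\kappa t-\sigma}\,dt\leq\delta^{-1}\|f_{0}\|_{r}^{2}.\label{intBound}
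\end{gather}
If $\kappa=1$, then also
\begin{equation}\label{parabolic}
\|f(t)\|_{t/2}\leq\|f_{0}\|_{0},\qquad\int_{0}^{\infty}\|\Lambda f(t)\|_{0}\,dt\leq4\|f_{0}\|_{0}.
\end{equation}
In both regimes, two small solutions with the same data coincide.
\end{theorem}

\subsection{Subadditivity of the weight}

The weight will be built from the functions
\[
q_{\rho}(k,l)=|k|\big(1-e^{-\rho\,\omega(k,l)/4}\big),\qquad\rho\geq0.
\]

\begin{lemma}\label{convex}
For fixed $\rho$ and $l$, both functions $k\mapsto\rho|l||k|\pm q_{\rho}(k,l)$ are nonnegative and subadditive on $\R^{d}$.
\end{lemma}

\begin{proof}
We may assume that $l\neq0$ and, by restriction to a line, that $d\geq2$. Put $\lambda=\rho|l|/4$ and $s=\theta_{k}\cdot\theta_{l}$. Then $q_{\rho}=|k|\psi(s)$ with $\psi(s)=1-e^{-\lambda(1-s)}$. On $[-1,1]$ we have
\[
0\leq\psi\leq2\lambda,\qquad|\psi'|\leq\lambda,\qquad
(1-s^{2})|\psi''|\leq2\lambda^{2}(1-s)e^{-\lambda(1-s)}\leq\lambda.
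\]
The first bound gives nonnegativity. Let $|k|=1$, and let $\mathsf P$ be the projection onto $k^{\perp}$. The Hessian of $q_{\rho}$ at $k$ is
\[
(\psi-s\psi')\,\mathsf P+\psi''\,\mathsf P\theta_{l}\otimes\mathsf P\theta_{l}.
\]
Since $|\mathsf P\theta_{l}|^{2}=1-s^{2}$, it lies between $-4\lambda\mathsf P$ and $4\lambda\mathsf P$. The Hessian of $\rho|l||k|$ is $4\lambda\mathsf P$. Both functions are thus convex on segments avoiding the origin, and on all segments by continuity. Being positively homogeneous of degree one, they are subadditive.
\end{proof}

\subsection{Nonlinear estimates}

\begin{proof}[Proof of Theorem \ref{existence}]
We take
\[
K_{0}=C_{0}^{2}\sum_{n\geq2}n^{3}2^{2-n},\qquad K=8K_{0},\qquad\delta\leq\min\Big\{\frac{1}{6K},\frac{c_{1}}{3}\Big\}.
\]
Let $\Pi_{R}$ be the projection onto $|k|\leq R$. We first estimate the solution of
\begin{equation}\label{truncated}
f_{t}=\kappa\big(-\Lambda f+\Pi_{R}N(f)\big),\qquad f(0)=\Pi_{R}f_{0}.
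\end{equation}
For $t\in I$, define $\rho=\rho(t)\geq0$ and $\chi=\chi(k,l,t)$ by
\[
\begin{aligned}
\rho&=r+t,&\chi&=1-e^{-\rho\,\omega(k,l)/4}&&\text{if }\kappa=1,\\
\rho&=r-\sigma-t,&\chi&=e^{-\rho\,\omega(k,l)/4}&&\text{if }\kappa=-1.
\end{aligned}
\]
In both cases $0\leq\chi\leq1$ and $\partial_{t}\chi=\frac14\omega e^{-\rho\omega/4}$. We define a weight $h$, together with an envelope $E$ supported in $|k|\leq R$, by
\begin{gather*}
h(k,t)=(r+\kappa t)|k|-K|k|\int\chi(k,l,t)E(l,t)\,dl,\\
\partial_{t}E=e^{h}\,\big|\widehat{\Pi_{R}N(f)}\big|,\qquad E(k,0)=e^{r|k|}\,\big|\widehat{\Pi_{R}f_{0}}(k)\big|.
\end{gather*}
With \eqref{truncated}, this is a locally Lipschitz ordinary differential equation for $(\hat f,E)$ in $L^{1}(\{|k|\leq R\})^{2}$. We work on the largest subinterval of $I$, starting at $0$, on which its solution exists and
\begin{equation}\label{bootstrap}
\int\langle k\rangle E\,dk<3\delta.
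\end{equation}

On this interval $K\int E\,dl\leq\sigma$ and $K\int|l|E\,dl\leq\frac12$. The first of these bounds gives
\begin{equation}\label{hBounds}
(r+\kappa t-\sigma)|k|\leq h\leq(r+\kappa t)|k|.
\end{equation}
Let $c=0$ if $\kappa=1$, and let $c=\sigma-K\int E\,dl$ if $\kappa=-1$. Then
\[
h-\frac{\rho}{2}|k|=c|k|+\Big(\frac12-K\int|l|E\,dl\Big)\rho|k|+K\int\big(\rho|l||k|-\kappa q_{\rho}(k,l)\big)E(l)\,dl.
\]
By Lemma \ref{convex}, the right side is nonnegative and subadditive. Thus $h\geq\rho|k|/2$, and for $k=k_{1}+\cdots+k_{n}$ we have
\begin{equation}\label{defect}
h(k)-\sum_{i}h(k_{i})\leq-\frac{\rho}{2}\,\Omega,\qquad\text{where }\Omega=\sum_{i}|k_{i}|-|k|.
\end{equation}

Next let $g=e^{h}|\hat f|$. Since $\chi\geq0$ and $\partial_{t}E\geq0$, we have
\[
\partial_{t}h\leq\kappa|k|-\frac K4|k|D,\qquad
D(k,t)=\int\omega(k,l)e^{-\rho\,\omega(k,l)/4}E(l,t)\,dl.
\]
Equation \eqref{truncated} then gives
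\begin{equation}\label{gIneq}
\partial_{t}g\leq-\frac K4|k|Dg+\partial_{t}E.
\end{equation}
As $g\leq E$ initially, $g\leq E$ throughout. In particular $|\Lambda f|_{0}\leq\int|k|g\,dk<c_{1}$.

We now bound the growth of $E$. By \eqref{series} and \eqref{defect}, with $k=k_{1}+\cdots+k_{n}$,
\[
\frac{d}{dt}\int\langle k\rangle E\,dk\leq\sum_{n\geq2}\int\langle k\rangle\,|\nu_{n}|\,e^{-\rho\Omega/2}\prod_{i=1}^{n}|k_{i}|g(k_{i})\,dk_{1}\cdots dk_{n}.
\]
The integrand is symmetric. At the cost of a factor $n^{2}$, we may restrict to the region in which $|k_{1}|$ is largest and the maximum in \eqref{nullBound} is attained at $i=2$. There we have $\langle k\rangle\leq n\langle k_{1}\rangle$ and $|\nu_{n}||k_{2}|\leq C_{0}^{n}\omega(k_{1},k_{2})$, as well as
\[
\Omega\geq|k_{1}|+|k_{2}|-|k_{1}+k_{2}|
=\frac{2|k_{1}|\,\omega(k_{1},k_{2})}{|k_{1}|+|k_{2}|+|k_{1}+k_{2}|}\geq\frac12\,\omega(k_{1},k_{2}).
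\]
Since $g\leq E$, the integral in $k_{2}$ contributes at most $D(k_{1})$. Each of the integrals in $k_{3},\dots,k_{n}$ contributes at most $1/(2C_{0})$. Hence
\begin{equation}\label{EIneq}
\frac{d}{dt}\int\langle k\rangle E\,dk\leq K_{0}\int\langle k\rangle|k|Dg\,dk.
\end{equation}
Because $K=8K_{0}$, inequalities \eqref{gIneq} and \eqref{EIneq} show that $\int\langle k\rangle(g+E)\,dk$ is nonincreasing. It follows that
\begin{equation}\label{closed}
\int\langle k\rangle g(t)\,dk+\int\langle k\rangle\big(E(t)-E(0)\big)\,dk\leq\|f_{0}\|_{r}.
\end{equation}
In particular $\int\langle k\rangle E\,dk\leq2\|f_{0}\|_{r}<2\delta$. This improves \eqref{bootstrap}, so the solution exists and \eqref{closed} holds on all of $I$.

We denote this solution by $f^{R}$. By \eqref{closed}, \eqref{hBounds}, and $h\geq0$, it satisfies \eqref{supBound} and
\begin{equation}\label{uniform}
\|f^{R}(t)\|_{0}\leq\|f_{0}\|_{r},\qquad
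\int_{I}\|\Pi_{R}N(f^{R})\|_{r+\kappa t-\sigma}\,dt\leq\|f_{0}\|_{r}.
\end{equation}
When $\kappa=1$ we may run the argument with $r=0$. Then
\[
|\hat f^{R}|\leq e^{-t|k|/2}g\leq e^{-t|k|/2}\sup_{s}E(k,s).
\]
As $E$ is nondecreasing in time, this gives both parts of \eqref{parabolic} for $f^{R}$.

To remove the truncation, fix $[0,T]\subset I$ and consider the maps
\[
\cB_{r}\ni f_{0}\longmapsto\big(f^{R},\,e^{\kappa t\Lambda}\Pi_{R}N(f^{R})\big)\in C([0,T];Y_{0})\times L^{1}(0,T;Y_{r-\sigma}).
\]
They are holomorphic, since \eqref{truncated} is a holomorphic ordinary differential equation, and they are uniformly bounded by \eqref{uniform}. Suppose that $f_{0}$ has spectrum in $|k|\leq\lambda$. By induction on $n$, the Taylor term of degree $n$ has spectrum in $|k|\leq n\lambda$ and does not depend on $R$ once $R\geq n\lambda$. By Lemma \ref{vitali}, the maps converge pointwise to a holomorphic limit. By \eqref{tame}, the limit is $(f,e^{\kappa t\Lambda}N(f))$, where $f$ is a small solution. Fatou's lemma gives \eqref{supBound} and \eqref{parabolic}. The second component is bounded by $\delta$ and vanishes to second order at $f_{0}=0$, so the Schwarz lemma gives \eqref{intBound}.

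Uniqueness for $\kappa=1$ is Lemma \ref{unique}(1). The data of any small stable solution belongs to $\cB_{0}$ if $\sigma$ is large enough, so every such solution satisfies $|\Lambda f(t)|_{t/2}<\delta$. If two of them agree at time $T$, then Lemma \ref{unique}(2) shows that they agree on $[t_{0},T]$ for each $t_{0}>0$, and hence on $[0,T]$. Reversing time, we obtain uniqueness for $\kappa=-1$.
\end{proof}

The solution satisfies the Duhamel formula
\begin{equation}\label{duhamel}
e^{\kappa t\Lambda}f(t)=f_{0}+\kappa\int_{0}^{t}e^{\kappa s\Lambda}N(f(s))\,ds,
\end{equation}
and \eqref{intBound} says that the integral converges absolutely in $Y_{r-\sigma}$. Taking $\sigma=1$ and $r=t+2$, we obtain the following.

\begin{corollary}\label{lifespan}
Let $\kappa=-1$ and $\sigma=1$. Let $g$ be a trigonometric polynomial on a torus, with largest wavenumber $\lambda>0$. The solution with data $\varepsilon g$ exists as long as $\varepsilon e^{\lambda t}\|g\|_{2}<\delta$, and for such $t$,
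\[
\|f(t)-\varepsilon e^{t\Lambda}g\|_{1}\leq\delta^{-1}\big(\varepsilon e^{\lambda t}\|g\|_{2}\big)^{2}.
\]
In particular, at a time $\lambda^{-1}\log(1/\varepsilon)-O(1)$ the solution is still holomorphic for $|\im x|<1$, and its amplitude is bounded below independently of $\varepsilon$.
\end{corollary}

\section{Existence and completeness of the moments}\label{momentSection}

Let $\cU=\{f\in Y_{0}:|\Lambda f|_{0}<\delta\}$, which is the union of the balls $\cB_{0}$ over all $\sigma>0$. By Theorem \ref{existence}, the stable flow is a semigroup of one-to-one maps $S_{t}:\cU\to\cU$. The moments of $f$ are the Fourier coefficients of
\begin{equation}\label{Mdef}
\cM(f)=\lim_{T\to\infty}e^{T\Lambda}S_{T}f.
\end{equation}
This definition is analogous to the normalization map of Foias and Saut \cite{FS}, except that here no resonant terms survive.

\begin{theorem}\label{moments}
Let $d\geq1$, let the viscosities be arbitrary, and let $\sigma>0$.
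\begin{enumerate}
\item For $r\geq0$ and $f\in\cB_{r}$, the limit \eqref{Mdef} exists in $Y_{r-\sigma}$. The map $\cM:\cB_{r}\to\cB_{r-\sigma}$ is holomorphic, and
\[
\|\cM(f)-f\|_{r-\sigma}\leq\delta^{-1}\|f\|_{r}^{2}.
\]
\item Along every small solution of \eqref{equation}, stable or unstable, the quantity $e^{\kappa t\Lambda}\cM(f(t))$ is conserved.
\item There is a holomorphic map $\cI:\cB_{\sigma}\to\cB_{0}$ such that $\cM(\cI(m))=m$.
\item The map $\cM$ is one-to-one on $\cU$.
\end{enumerate}
Consequently, every small solution is given by
\begin{equation}\label{formula}
f(t)=\cI\big(e^{-\kappa t\Lambda}\cM(f_{0})\big)
\end{equation}
whenever the argument of $\cI$ lies in $\cB_{\sigma}$. For $f_{0}\in\cB_{r}$, this is the case if $r+\kappa t\geq2\sigma$.
\end{theorem}

\begin{proof}
Let $\cM_{T}=e^{T\Lambda}S_{T}$. By \eqref{duhamel} and the proof of Theorem \ref{existence}, $\cM_{T}$ is holomorphic from $\cB_{r}$ to $Y_{r-\sigma}$, and $\|\cM_{T}(f)\|_{r-\sigma}\leq\|f\|_{r}$. Statement (1) now follows from \eqref{intBound} and Lemma \ref{vitali}(3). The semigroup property gives $\cM(S_{t}f)=e^{-t\Lambda}\cM(f)$. This is (2) for $\kappa=1$, and time reversal gives it for $\kappa=-1$.

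We turn to (3). For $m\in\cB_{\sigma}$, let $\cI_{T}(m)$ be the value at time $T$ of the unstable solution with data $e^{-T\Lambda}m\in\cB_{T+\sigma}$. By Theorem \ref{existence}, the map $\cI_{T}:\cB_{\sigma}\to\cB_{0}$ is well defined and holomorphic, and
\begin{equation}\label{inverseT}
\|\cI_{T}(m)\|_{0}\leq\|m\|_{\sigma},\qquad\cM_{T}(\cI_{T}(m))=m.
\end{equation}
Let $I_{T,n}$ be the Taylor terms of $\cI_{T}$. Let $M_{T,j}:Y_{0}^{j}\to Y_{-\sigma}$ be the symmetric multilinear Taylor terms of $\cM_{T}$, so that $M_{T,1}$ is the inclusion. By \eqref{inverseT}, we have $I_{T,1}(m)=m$ and
\[
I_{T,n}(m)=-\sum_{j=2}^{n}\ \sum_{n_{1}+\cdots+n_{j}=n}M_{T,j}\big(I_{T,n_{1}}(m),\dots,I_{T,n_{j}}(m)\big),\qquad n\geq2.
\]
If $m$ has spectrum in $|k|\leq\lambda$, then $I_{T,n}(m)$ has spectrum in $|k|\leq n\lambda$, where the norms of $Y_{0}$ and $Y_{-\sigma}$ are equivalent. By Lemma \ref{vitali}(3) and induction on $n$, each $I_{T,n}(m)$ converges in $Y_{0}$ as $T\to\infty$. Lemma \ref{vitali} then shows that $\cI_{T}$ converges pointwise on $\cB_{\sigma}$ to a holomorphic map $\cI$. The uniform Lipschitz bound on $\cM_{T}$ lets us pass to the limit in \eqref{inverseT}, which proves (3).

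For (4), take two elements of $\cU$ with the same moments, and choose $\sigma$ so that both lie in $\cB_{0}$. Let $f$ be either one, and put $f_{1}=S_{3\sigma}f\in\cB_{2\sigma}$. Then $\cM_{T}(f_{1})\to\cM(f_{1})$ in $Y_{\sigma}$, with $\|\cM_{T}(f_{1})\|_{\sigma}\leq\|f\|_{0}<\delta$. By uniqueness, $\cI_{T}(\cM_{T}(f_{1}))=f_{1}$. Letting $T\to\infty$, we find
\[
S_{3\sigma}f=\cI\big(e^{-3\sigma\Lambda}\cM(f)\big).
\]
Since $S_{3\sigma}$ is one-to-one, the two elements coincide. Finally, the two sides of \eqref{formula} have the same moments by (2) and (3), so they are equal by (4).
\end{proof}

\begin{remark}
The moments decide solvability of the unstable problem, up to a shift of $2\sigma$ in time. Let $f_{0}\in\cU$. If $\cM(f_{0})\in\cB_{T+\sigma}$, then $S_{T}\,\cI(e^{T\Lambda}\cM(f_{0}))=f_{0}$, so there is a small solution on $[0,T]$ with $f(T)\in\cB_{0}$. Conversely, if there is such a solution, then $\cM(f_{0})\in\cB_{T-\sigma}$.
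\end{remark}

\begin{remark}
In the one-phase case we recover Richardson's moments. Let $\mu_{+}=0$ and $d=1$, and let $f$ be $2\pi$-periodic with mean zero. For $k\geq1$, Richardson's moment $\mathfrak r_{k}(f)$ is the $k$th Fourier coefficient of $e^{kf}/k$, and $e^{kt}\mathfrak r_{k}(S_{t}f)$ is constant by Green's identity. We expand the exponential and let $t\to\infty$. By \eqref{supBound}, the products containing a negative frequency contribute $O(e^{-2t})$. Hence $k\mathfrak r_{k}(f)$ is the coefficient of $\zeta^{k}$ in
\[
\exp\Big(k\sum_{j\geq1}\widehat{\cM(f)}(j)\,\zeta^{j}\Big).
\]
The two families of moments thus differ by a triangular polynomial change of variables.
\end{remark}

\section{Analyticity at small slope with $d=1$}\label{analyticitySection}

In this section $d=1$, and $f$ is real and periodic. We decrease the absolute constant $\delta$ where needed. Our aim is to show that an unstable solution cannot create a singularity while it is small. The loss $\sigma$ in Theorem \ref{existence} prevents us from seeing this in Fourier variables, so we follow the complexified interface along characteristics. For related uses of the Schwarz function see \cite{ASN,crowdy,howison}, and for complex continuation of the contour equation see \cite{CCFG,shi}.

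We run time in the stable direction. Fix $f_{0}\in\cB_{0}$ and $T>0$, and let $f(t)=S_{t}f_{0}$. The functions
\[
U_{\pm}=\mu_{\pm}(\partial_{x}\mp i\partial_{y})\Phi_{\pm}
\]
are holomorphic in the variable $z_{\pm}=x\pm iy$, in the domains
\[
H_{\pm}(t)=\{z\in\C:\im z>\pm f(\re z,t)\}.
\]
In the proof of Lemma \ref{symbol}, the flattened velocities are holomorphic functions of $b=\Lambda f$ with values in $\cZ$. They vanish at $b=0$ and commute with translations. Thus $U_{\pm}$ are continuous up to the interface, jointly with $t$, and comparing $b$ with its translates gives
\begin{equation}\label{Ubounds}
|U_{\pm}|\leq C|\Lambda f(t)|_{0},\qquad|\partial_{z}U_{\pm}|\leq C|\Lambda^{2}f(t)|_{0}.
\end{equation}

Let $\varphi_{\pm}=\Phi_{\pm}|_{y=f}$. On the interface, $(1\pm if_{x})U_{\pm}=\mu_{\pm}(\partial_{x}\varphi_{\pm}\mp if_{t})$. We subtract these identities and use $\mu_{-}\varphi_{-}-\mu_{+}\varphi_{+}=-f$, obtaining
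\begin{equation}\label{transport}
f_{t}+(i+U_{+}+U_{-})f_{x}=i(U_{+}-U_{-}),\qquad U_{\pm}=U_{\pm}(x\pm if,t).
\end{equation}
By \eqref{parabolic} and \eqref{tame}, $f$ and $f_{t}$ are holomorphic for $|\im x|<t/2$, and $|f_{x}|<\delta$ there. Hence $x\pm if(x,t)\in H_{\pm}(t)$ for $0<\im x<t/2$, and \eqref{transport} continues to hold in this strip. Its characteristics, in the variables $z_{\pm}=x\pm if$, solve
\begin{equation}\label{ode}
\dot z_{+}=i+2U_{-}(z_{-},t),\qquad\dot z_{-}=i+2U_{+}(z_{+},t).
\end{equation}
The slope $f_{x}$ does not appear in \eqref{ode}.

We extend $U_{\pm}(\cdot,t)$ to $\C$ so as to be constant on vertical lines below $\partial H_{\pm}(t)$. By \eqref{Ubounds} and \eqref{parabolic}, the Lipschitz constant of the extension has time integral $O(\delta)$, while its supremum is $O(\delta)$ and has time integral $O(\delta\sigma)$. So \eqref{ode} has a flow $\Psi_{t,s}$ on $\C^{2}$, from time $s$ to time $t$, for all $s,t\in[0,T]$. With the maximum norm on $\C^{2}$ and $\mathbf i=(i,i)$, it satisfies
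\begin{equation}\label{flow}
\begin{gathered}
\operatorname{Lip}(\Psi_{t,s}-\mathrm{id})\leq C\delta,\\
|\Psi_{t,s}(Z)-Z-(t-s)\mathbf i|\leq C\delta\min\{|t-s|,\sigma\}.
\end{gathered}
\end{equation}
For $Z=(z_{+},z_{-})$ we write $x(Z)=(z_{+}+z_{-})/2$ and $y(Z)=(z_{+}-z_{-})/(2i)$. We also set
\[
\cD(t)=H_{+}(t)\times H_{-}(t),\qquad\gamma_{t}(\xi)=\big(\xi+if(\xi,t),\,\xi-if(\xi,t)\big).
\]

\begin{lemma}\label{inside}
Let $\alpha\in\R$, $0\leq s\leq\tau\leq T$, and $\eta>0$. If
\[
|Z-\Psi_{\tau,s}\gamma_{s}(\alpha)-\eta\mathbf i|\leq\eta/4,
\]
then $\Psi_{t,\tau}$ is holomorphic near $Z$ for every $t\in[s,T]$.
\end{lemma}

\begin{proof}
On the real axis $|f_{t}|\leq2\delta$. Together with \eqref{flow}, this gives
\[
|\Psi_{t,\tau}(Z)-\gamma_{t}(\alpha)-(t-s+\eta)\mathbf i|\leq\tfrac12(t-s+\eta),\qquad s\leq t\leq T.
\]
Since $|f_{x}|<1$, it follows that $\Psi_{t,\tau}(Z)\in\cD(t)$ on $[s,T]$. By compactness, the same is true of nearby trajectories. The vector field \eqref{ode} is holomorphic in $\cD(t)$, so the flow is holomorphic near $Z$.
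\end{proof}

\begin{lemma}\label{graph}
Suppose that $f(\cdot,T)$ extends holomorphically to the strip $\Sigma=\{|\im x|<T+\sigma\}$. Then $\Psi_{T,s}\gamma_{s}(\R)\subset\gamma_{T}(\Sigma)$ for all $s\in[0,T]$.
\end{lemma}

\begin{proof}
Let $G(Z)=y(Z)-f(x(Z),T)$, which is holomorphic where $x(Z)\in\Sigma$. By \eqref{flow}, we have $0\leq\im x(Z)\leq T+\sigma/2$ on each curve $\Psi_{T,s}\gamma_{s}(\R)$. We call $s$ good if $G$ vanishes on this curve. The good times form a closed set containing $T$. It suffices to show that if $s>0$ is good, then so is every $s'<s$ close to $s$.

Let $\eta_{0}>0$ be small. By Lemma \ref{inside} with $\tau=s$, the function $\xi\mapsto G(\Psi_{T,s}\gamma_{s}(\xi))$ is holomorphic for $0<\im\xi<\eta_{0}$. It is continuous up to the real axis and vanishes there, so it vanishes identically.

Given $\alpha\in\R$, we now solve
\[
\dot\xi=i+U_{+}(\xi+if(\xi,t),t)+U_{-}(\xi-if(\xi,t),t),\qquad\xi(s')=\alpha.
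\]
If $s-s'$ is small, independently of $\alpha$, then $0<\im\xi(t)<\min\{\eta_{0},t/4\}$ for $s'<t\leq s$. By \eqref{transport}, the curve $\gamma_{t}(\xi(t))$ solves \eqref{ode}. Thus $\Psi_{T,s'}\gamma_{s'}(\alpha)=\Psi_{T,s}\gamma_{s}(\xi(s))$, and $G$ vanishes at this point.
\end{proof}

With these lemmas we can prove the two results on singularities.

\begin{theorem}\label{radius}
Let $d=1$, and let $f_{0}\in\cB_{0}$ be real and periodic. If $S_{T}f_{0}$ extends holomorphically to $|\im x|<T+\sigma$ for some $T>0$, then $f_{0}$ is real analytic. Consequently, if $f_{0}$ is not real analytic, then the radius of analyticity of $S_{t}f_{0}$ lies in $[t-\sigma,t+\sigma]$ for all $t>0$.
\end{theorem}

\begin{proof}
By Lemma \ref{graph}, $\Psi_{T,0}\gamma_{0}(\alpha)=\gamma_{T}(\xi(\alpha))$ for a curve $\xi:\R\to\Sigma$. By \eqref{flow}, the functions $\xi(\alpha)-\alpha$ and $f(\xi(\alpha),T)$ have Lipschitz constants $O(\delta)$. So $\xi(\R)$ is a graph over the real axis, and $|f_{x}(\cdot,T)|\leq C\delta$ on it.

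Fix $\alpha_{0}\in\R$, and take a disc about $\xi(\alpha_{0})$ in which $|f_{x}(\cdot,T)|\leq2C\delta$. On this disc define
\[
X=x\circ\Psi_{0,T}\circ\gamma_{T},\qquad F=y\circ\Psi_{0,T}\circ\gamma_{T}.
\]
Then $X(\xi(\alpha))=\alpha$ and $F(\xi(\alpha))=f_{0}(\alpha)$. The map $X-\mathrm{id}$ has Lipschitz constant $O(\delta)$. Hence $X$ is a homeomorphism onto a neighborhood of $\alpha_{0}$, and $\im X(\xi(\alpha)+i\eta)$ has the sign of $\eta$. For $\eta>0$, Lemma \ref{inside} with $s=0$ and $\tau=T$ shows that $X$ and $F$ are holomorphic near $\xi(\alpha)+i\eta$.

It follows that $F\circ X^{-1}$ is holomorphic in an upper half-disc centered at $\alpha_{0}$. It is continuous up to the real axis, where it equals the real function $f_{0}$. By Schwarz reflection, $f_{0}$ is analytic at $\alpha_{0}$. The lower bound on the radius is \eqref{supBound}.
\end{proof}

\begin{theorem}\label{noMoore}
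Let $d=1$ and $\kappa=-1$, and let the viscosities be arbitrary. Let $f$ be a real periodic solution on $[0,T)$, with $T<\infty$, whose initial data is an entire function. If
\[
\sup_{t<T}|\Lambda f(t)|_{0}<\delta,
\]
then $f$ extends beyond time $T$ as a solution which is real analytic in $x$ at every time.
\end{theorem}

\begin{proof}
Since $f_{t}$ is bounded in $W$, $f(t)$ converges in $W$ to some $f_{*}$ as $t\to T$, and $f_{*}\in\cU$ by Fatou's lemma. For $0<\epsilon<t\leq T$, Lemma \ref{unique}(1) gives
\[
|f(T-t)-S_{t}f_{*}|_{0}\leq|f(T-\epsilon)-S_{\epsilon}f_{*}|_{0}.
\]
The right side tends to zero with $\epsilon$, so $f(T-t)=S_{t}f_{*}$. In particular $f$ is analytic before time $T$, and $S_{T}f_{*}$ is entire. We choose $\sigma$ with $f_{*}\in\cB_{0}$ and apply Theorem \ref{radius}. It shows that $f_{*}$ is analytic, so $|\Lambda f_{*}|_{r_{*}}<\delta$ for some $r_{*}>0$.

By \eqref{tame}, for $0\leq r'<r\leq r_{*}$ the right side of \eqref{equation} maps a ball of fixed radius about $f_{*}$ in $Y_{r}$ into $Y_{r'}$, with bound and Lipschitz constant $O(1/(r-r'))$. Under these hypotheses, the abstract Cauchy--Kovalevskaya theorem \cite{nishida} provides a solution with data $f_{*}$ and with values in $Y_{r_{*}/2}$ for a short time. This is the required extension.
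\end{proof}

\section{Concluding remarks}\label{conclusion}

In Moore's asymptotics for vortex sheets, the Fourier coefficients at the singular time have size $|k|^{-5/2}/|\log\varepsilon|$, so the Wiener norm of the slope tends to zero with $\varepsilon$. The singularity arises because the speed of the complex characteristics depends on the complexified slope, and the characteristics form an envelope. In \eqref{ode} there is no such dependence, and Theorem \ref{noMoore} excludes this behavior. There is no conflict with the singular solutions of \cite{SCH}. Theorem \ref{radius} says that a singularity which appears at small slope comes from initial data that already had a complex singularity, at a distance close to the time of its arrival.

The dependence of the weight on direction is needed when $d\geq2$. On the circle of length $2\pi$, every interaction with $\nu_{n}\neq0$ has $\Omega\geq2$, and an isotropic weight would suffice. In higher dimensions $\Omega$ can be arbitrarily small. Since $\sup_{\omega}\omega e^{-t\omega}$ is of order $1/t$, an isotropic weight in our argument would lose a multiple of $\log t$ from the radius, and it would not give the bounds of Theorem \ref{moments}.

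Finally, all of our results require $|\Lambda f|_{0}<\delta$, and we have not tried to match the explicit constants of \cite{GGPS}. Unlike Richardson's moments, the two-phase moments are given by a limit, or by a convergent power series, rather than by a closed formula. The relation $\cM(f)=e^{t\Lambda}\cM(S_{t}f)$ extends them to any interface whose stable evolution eventually enters $\cU$. We do not know whether they extend to general interfaces, or whether the unstable solution with data $\varepsilon\cos x$ becomes singular after leaving $\cU$.

\end{document}
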